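\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HF}{\operatorname{HF}}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of periodic orbits in the Conley conjecture]{Growth of periodic orbits in the Conley conjecture for the cotangent bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The proofs of the Conley conjecture produce about $K/\log K$ contractible periodic orbits of period at most $K$. We improve this count in all dimensions and without non-degeneracy assumptions. For Hamiltonians on a cotangent bundle which are quadratic at infinity, the growth is at least linear on logarithmic average. It is at least $K^{1+\alpha}/\log K$, with $\alpha>0$, if the time derivative of the Hamiltonian is subquadratic. One can take $\alpha=1/2$ for Hamiltonians autonomous at infinity, and also for all Hamiltonians on closed symplectically aspherical manifolds. For Tonelli Hamiltonians we obtain $K^2/\log K$.
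\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{Main results}

This paper gives lower bounds for the number of periodic orbits whose existence is asserted by the Conley conjecture. Throughout, $B$ is a closed connected Riemannian manifold of dimension $n\geq1$, not necessarily orientable, and points of $T^*B$ are written $(q,\xi)$. As in \cite{AS1,He}, a smooth Hamiltonian $H\colon S^1\times T^*B\to\R$ is called \emph{quadratic at infinity} if, for some constants $h_0>0$ and $h_1,h_2\geq0$,
\begin{enumerate}
\item[\textbf{(H1)}] $dH(\xi\,\partial_\xi)-H\geq h_0|\xi|^2-h_1$;
\item[\textbf{(H2)}] $|\nabla_qH|\leq h_2(1+|\xi|^2)$ and $|\nabla_\xi H|\leq h_2(1+|\xi|)$.
\end{enumerate}
One of our estimates also requires the time derivative to be subquadratic:
\begin{enumerate}
\item[\textbf{(H3)}] $|\partial_tH|\leq h_3(1+|\xi|)^\sigma$ for some $h_3\geq 0$ and some real $\sigma<2$.
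\end{enumerate}

By a \emph{periodic orbit} we always mean a contractible one of integer period. It is \emph{simple} if it is not an iterate of another such orbit. Let $N(k)\in\{0,1,\dots,\infty\}$ be the number of simple $k$-periodic orbits, counted up to integer shifts of time, and let $P(K)=\sum_{k\leq K}N(k)$.

\begin{thm}[Quantitative Conley Conjecture]
\label{thm:main}
Let $H$ be quadratic at infinity on $T^*B$, with $N(1)<\infty$. Then there is a constant $c>0$ such that the following holds for all sufficiently large $K$.
\begin{enumerate}
\item[(i)] We have $\sum_{k\leq K}N(k)/k\geq c\log K$. In particular, $\limsup P(K)/K>0$.
\item[(ii)] If $H$ also satisfies \textup{(H3)}, then
\begin{equation}
\label{eq:main}
\sum_{cK\leq k\leq K}N(k)\ \geq\ c\,\frac{K^{1+\alpha}}{\log K}
\end{equation}
with $\alpha=\frac12-\frac1{4-\sigma}>0$. If $H$ is autonomous outside a compact set, then \eqref{eq:main} holds with $\alpha=\frac12$.
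\end{enumerate}
\end{thm}

On a closed manifold the same method needs no growth conditions.

\begin{thm}
\label{thm:closed}
Let $H$ be a one-periodic Hamiltonian on a closed symplectically aspherical manifold, with $N(1)<\infty$. Then \eqref{eq:main} holds with $\alpha=\frac12$, for some $c>0$ and all sufficiently large $K$.
\end{thm}

For convex systems we can go further. We call $H$ \emph{Tonelli} if it is fiberwise superlinear, its fiberwise Hessian is positive definite, and its flow is complete. None of (H1)--(H3) is assumed here.

\begin{thm}
\label{thm:Tonelli}
Let $H$ be a one-periodic Tonelli Hamiltonian on $T^*B$, with $N(1)<\infty$. Then there is $c>0$ such that, for every sufficiently large prime $p$, the action takes at least $cp$ distinct values on the simple $p$-periodic orbits. Consequently, $P(K)\geq c'K^2/\log K$ for some $c'>0$ and all large $K$.
\end{thm}

The Conley conjecture states that $N(1)<\infty$ forces simple orbits of arbitrarily large period. After the weakly non-degenerate case \cite{SZ} and the case of surfaces \cite{FH}, it was proved for tori by Hingston \cite{Hi} and for closed symplectically aspherical manifolds by Ginzburg \cite{Gi}. Hein \cite{He} proved it for cotangent bundles of oriented manifolds under (H1) and (H2). The convex case is due to Long, Lu and Mazzucchelli \cite{Lo,Lu,Ma}.

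The Floer theoretic proofs give $N(p)\geq1$ for every large prime $p$. This yields $P(K)\geq cK/\log K$, and a bound of order $\log\log K$ for the sum in Theorem~\ref{thm:main}(i). To our knowledge, no better order of growth was known in this generality above dimension two; see the survey \cite{GG3}. (The bound $K^2/\log K$ in the recent paper \cite{BSWX} counts periodic points, and so also corresponds to one orbit for each prime.) The problem list \cite{ABB} asks whether $\liminf \log P(K)/\log K\geq2$ on closed aspherical manifolds. Theorem~\ref{thm:closed} raises the known exponent from $1$ to $3/2$, and Theorem~\ref{thm:Tonelli} attains the exponent $2$ for Tonelli systems.

\begin{rmk}
We do not reach the exponent $2$ in Theorems~\ref{thm:main} and~\ref{thm:closed}; see, however, Remark~\ref{rmk:nonres}. If $H$ is neither Tonelli nor satisfies (H3), our only improvement of \cite{He} is Theorem~\ref{thm:main}(i). A typical non-convex Hamiltonian satisfying (H1)--(H3) is $\frac12|\xi-A_t(q)|^2+U(t,q,\xi)$, where $U$ and its first derivatives are bounded.
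\end{rmk}

\begin{rmk}
The order $p$ in Theorem~\ref{thm:Tonelli} is optimal. The pendulum $\frac12\xi^2+\eps\cos2\pi q$ with small $\eps>0$ has $N(1)=2$. The period of its librations exceeds one and increases strictly with the energy. Hence its simple $p$-periodic orbits have fewer than $p$ distinct actions.
\end{rmk}

The orbits in \eqref{eq:main} are forced by a single orbit of the following kind.

\begin{definition}
An isolated periodic orbit $y$ is \emph{rotating} if its mean index $\Delta(y)$ and its rational local Floer homology are both non-zero.
\end{definition}

\begin{thm}
\label{thm:cover}
Let $H$ and $\alpha$ be as in Theorem~\ref{thm:main}(ii) or Theorem~\ref{thm:closed}, and assume that $H$ has a rotating one-periodic orbit. Then there is a constant $C$ such that, for all large $K$ and all $\nu\geq1$, the primes $p\in[K,2K]$ with $N(1)+N(p)\leq\nu$ can be covered by at most $C\nu K^{1-2\alpha}$ intervals of length $C\nu$.
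\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii) and Theorem \ref{thm:closed}]
If $N(m)=\infty$ for all large primes $m$, there is nothing to prove. Otherwise Lemma~\ref{lem:rotating} below provides $m$ such that Theorem~\ref{thm:cover} applies to $H'=mH(mt,\cdot)$. Let $N'$ be the counting function of $H'$, and put $\nu=\eta K^\alpha$ with $\eta>0$.

By the Brun--Titchmarsh inequality \cite{MV}, an interval of length $L\geq2$ contains $O(L/\log L)$ primes. So for large $K$ at most $C'\eta^2K/\log K$ primes in $[K,2K]$ satisfy $N'(1)+N'(p)\leq\nu$, where $C'$ does not depend on $\eta$. Fix $\eta$ with $C'\eta^2<1/2$. By the prime number theorem, $N'(p)\geq\eta K^\alpha/2$ for at least $K/(3\log K)$ primes in $[K,2K]$.

Each of these orbits of $H'$ is an iterate of a simple orbit of $H$ with period in $[K,2mK]$. A simple orbit of $H$ gives rise to at most $m$ simple orbits of $H'$. This implies \eqref{eq:main}.
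\end{proof}

\subsection{Organization of the paper}
Section~\ref{sec:prelims} fixes conventions and states the Floer theoretic results that we quote. Theorem~\ref{thm:cover}, Theorem~\ref{thm:main}(i) and Theorem~\ref{thm:Tonelli} are proved in Sections~\ref{sec:cover}, \ref{sec:linear} and~\ref{sec:Tonelli}. These three sections are independent of each other.

\section{Preliminaries}
\label{sec:prelims}

Here $(M^{2n},\omega)$ is either $T^*B$ with $\omega=d(\xi\,dq)$, or a closed manifold on which $\omega$ and $c_1$ vanish on $\pi_2(M)$. In the first case, $H$ is quadratic at infinity.

\subsection{Hamiltonian flows}
\label{sec:flows}

We define $X_H$ by $i_{X_H}\omega=-dH$ and write $H^{(k)}$ for $H$ regarded as a $k$-periodic Hamiltonian. After rescaling time, $H^{(k)}$ becomes the one-periodic Hamiltonian $kH(kt,\cdot)$, which inherits each of (H1)--(H3). The action of a $k$-periodic orbit $x$ with capping disk $v$ is
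\[
\A(x)=\int v^*\omega-\int_0^kH_t(x(t))\,dt.
\]
The Conley--Zehnder index is normalized to be $n$ at a non-degenerate minimum of a $C^2$-small autonomous Hamiltonian. Thus our action and index are the negatives of those in \cite{He}. Both the action and the mean index $\Delta$ of \cite{SZ} are homogeneous under iteration.

On $T^*B$, the action $\int \xi\,dq-H\,dt$ is also defined for non-contractible loops. Condition (H1) gives
\begin{equation}
\label{eq:L2}
\A(x)\geq h_0\int_0^k|\xi|^2\,dt-h_1k
\end{equation}
for every $k$-periodic solution. Together with (H2), this shows that for fixed $k$ the solutions with action below a given bound form a compact set; see \cite{AS1}.

In particular, the one-periodic solutions with action at most $a$ lie in finitely many free homotopy classes. For a large prime $p$, none of these classes has order $p$. Therefore:
\begin{equation}
\label{eq:free}
\begin{gathered}
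\text{for fixed $a$ and every large prime $p$, the group $\Z_p$ of time shifts}\\
\text{acts freely on the simple $p$-periodic orbits of action at most $ap$.}
\end{gathered}
\end{equation}
The same argument applies to closed $M$. It also applies to Tonelli Hamiltonians, for which the compactness is proved in \cite{AF}.

Passing to the orientation cover of $B$ changes each $N(k)$ by a factor between $1$ and $2$. So in Theorem~\ref{thm:main} we may, and do, assume that $B$ is oriented.

\subsection{Periodic orbits and Floer homology}

We write $\HF_*^I(F;\F)$ for the Floer homology of a periodic Hamiltonian $F$, taken over contractible orbits with action in the open interval $I$ and with coefficients in a field $\F$. The end points of $I$ are always chosen outside the action spectrum.

For closed $M$ we have $\HF_n(F;\F)\neq0$, and $\HF_d(F;\F)=0$ for $|d|>n$. For $F$ quadratic at infinity, $\HF_*(F;\F)\cong H_*(\Lambda_0B;\F)$, where $\Lambda_0B$ is the space of contractible loops \cite{AS1}. The constant loops give a non-zero class $[B]$ in degree $n$. (Other orientation conventions twist this isomorphism by a local system. This does not affect local Floer homology.)

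In Section~\ref{sec:cover} we also use the standard theory for Hamiltonians on $T^*B$ which are \emph{linear at infinity}. These equal $\kappa(t)|\xi|+\kappa_0(t)$ for large $|\xi|$, where $\int\kappa>0$ is not the length of a closed geodesic. Suppose that such a Hamiltonian depends only on $(t,|\xi|)$ for $|\xi|\geq r$, and that the almost complex structure is of contact type there. Then the maximum principle keeps all Floer trajectories between orbits in $\{|\xi|<r\}$ inside $\{|\xi|\leq r\}$.

For closed $M$, and for Hamiltonians linear at infinity, filtered Floer homology is invariant under reparametrization of time and has the following continuity property. If $F-F'$ depends only on $t$ outside a compact set and $\int\max|F_t-F'_t|\,dt\leq\eps$, then the natural map $\HF^{I-\eps}_*(F')\to\HF^{I+\eps}_*(F')$ factors as
\begin{equation}
\label{eq:cont}
\HF^{I-\eps}_*(F')\to\HF^{I}_*(F)\to\HF^{I+\eps}_*(F').
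\end{equation}

\subsection{Local Floer homology}

An isolated orbit $x$ has local Floer homology $\HF_*(F,x;\F)$; see \cite{GG2}. It is computed by a finite complex defined over $\Z$, so non-vanishing over $\Q$ implies non-vanishing over every field. If $I$ contains the actions of only finitely many orbits and $\HF_d^I(F;\F)\neq0$, then one of these orbits has $\HF_d(F,x;\F)\neq0$. If they all have the same action, then $\HF^I_*(F;\F)$ is the direct sum of their local groups. Moreover,
\begin{equation}
\label{eq:support}
\HF_d(F,x;\F)\neq0\quad\Longrightarrow\quad|d-\Delta(x)|\leq n.
\end{equation}

Following \cite{He}, an isolated orbit with $\Delta(x)=0$ and $\HF_n(F,x;\F_2)\neq0$ is called a \emph{symplectically degenerate minimum}.

\begin{thm}[{\cite[Theorem 1.7]{He}; \cite{Gi}, \cite[Theorem 1.17]{GG1}}]
\label{thm:SDM}
Let $H$ have a one-periodic symplectically degenerate minimum of action $a$, and let $\F=\F_2$ or $\Q$. For every small $\eps>0$ and all large $k$ there is $\delta_k\in(0,\eps)$ such that
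\[
\HF_{n+1}^{(ka+\delta_k,\,ka+\eps)}(H^{(k)};\F)\neq0.
\]
\end{thm}

For closed $M$, the cited results are applied to $(M,-\omega,-H)$. Since \cite{He} works over $\F_2$, we explain why its proof gives the rational statement as well; the same applies to \cite{GG1}. That proof constructs a monotone homotopy map between two model Hamiltonians which factors through the above group. It shows that, in degree $n+1$, this map is an isomorphism $\F_2\to\F_2$ between the direct summands generated by the orbits in a small ball. The splitting comes from an energy estimate, so it is defined over $\Z$. In the ball the models are radial, up to an isospectral deformation. For large $k$, their only orbits in the action interval that contribute to the degrees $n$, $n+1$ and $n+2$ form one Morse--Bott sphere of once covered circles. Hence both integral summands in degree $n+1$ are infinite cyclic. The map between them is multiplication by an odd integer, and so it is non-zero over $\Q$.

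\begin{lemma}
\label{lem:rotating}
Assume that $N(1)<\infty$ and that $N(m)<\infty$ for infinitely many primes $m$. Then for some $m\geq1$ there are only finitely many $m$-periodic orbits, and one of them is rotating.
\end{lemma}

\begin{proof}
Since $\HF_n(H;\Q)\neq0$, some one-periodic orbit $x$ has $\HF_n(H,x;\Q)\neq0$. If $\Delta(x)\neq0$, take $m=1$. Otherwise $x$ is a symplectically degenerate minimum. Take a large prime $m$ with $N(m)<\infty$. By Theorem~\ref{thm:SDM}, some $m$-periodic orbit $y$ has $\HF_{n+1}(H^{(m)},y;\Q)\neq0$. Then $\Delta(y)\geq1$ by \eqref{eq:support}.
\end{proof}

\subsection{Equivariant Floer homology}

Let $p$ be an odd prime. Let $F$ be one-periodic with $F^{(p)}$ non-degenerate; if $M=T^*B$, assume that $F$ and $F^{(p)}$ are linear at infinity. Let $I$ be an interval such that $\Z_p$ acts freely on the simple $p$-periodic orbits with action in $I$.

Denote by $(C_I^*,d)$ the Floer cochain complex of $F^{(p)}$ over $\F_p$ in the interval $I$. It is finite-dimensional and dual to the chain complex. Put $\mathcal R=\F_p[u,u^{-1}]\langle\theta\rangle$, where $\deg u=2$, $\deg\theta=1$ and $\theta^2=0$. Shelukhin and Zhao \cite{ShZ}, extending work of Seidel \cite{Se}, construct a \emph{Tate differential} $\hat d$ on $\hat C_I=C_I^*\otimes\mathcal R$ with the following properties.
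\begin{enumerate}
\item[\textbf{(T1)}] The map $\hat d$ has total degree one. It is the sum of $\pm d$ and of terms that strictly raise the degree in $\mathcal R$.
\item[\textbf{(T2)}] The map $\hat d$ does not decrease the action, and the complex for a subinterval of $I$ is the corresponding subquotient of $\hat C_I$. The action preserving part of $\hat d$ is the algebraic Tate differential for the action of $\Z_p$ on the vector space $C^*_I$ by signed time shifts. In particular, this part is acyclic on the span of any invariant set of freely permuted generators.
\item[\textbf{(T3)}] If $I=pJ$, then the cohomology of $\hat C_I$ is non-zero if and only if $\HF^J_*(F;\F_p)\neq0$.
\end{enumerate}
The first two properties are part of the construction. The third follows from the main theorem of \cite{ShZ}, which identifies the Tate cohomology in the interval $pJ$ with the Floer cohomology of $F$ in the interval $J$, tensored with $\mathcal R$. (That paper uses Laurent series in $u$. Here all sums are finite for degree reasons.)

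\section{Proof of Theorem \ref{thm:cover}}
\label{sec:cover}

\subsection{Outline of the proof}

Let $y$ be the rotating orbit. If there are at most $\nu$ orbits of period $p$, then their indices leave gaps on both sides of $p\Delta(y)$, at distance $O(\nu)$. We cut the Tate complex at these gaps. This produces non-zero filtered Floer homology in a degree $p\Delta(y)+O(\nu)$, so the degree moves with $p$.

On the other hand, when $p$ varies, the homology in a fixed action interval can change only if some orbit has action close to an end point. For a well chosen interval this happens $O(\nu)$ times. Hence only $O(\nu)$ degrees ever occur, which confines $p$ to $O(\nu)$ intervals of length $O(\nu)$.

Smith theory was used to detect periodic orbits by Shelukhin \cite{Sh}, and the idea of comparing two nearby prime iterates goes back to G\"urel \cite{Gur}. We add to these the truncation in degree and the averaging over the action interval.

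Adding a constant to $H$, we assume that $\A(y)=0$. Fix $\delta\in(0,1]$ such that every one-periodic orbit with action in $[-3\delta,3\delta]$ has action zero, and set
\[
W=(-3\delta K,3\delta K).
\]

\subsection{The function $\hat H$}

\begin{lemma}
\label{lem:hat}
There is a constant $C_0$ with the following property. For each large $K$ there are a one-periodic Hamiltonian $\hat H$, all of whose iterates are linear at infinity if $M=T^*B$, and a number $1\leq E\leq C_0K^{1-2\alpha}$ such that:
\begin{enumerate}
\item[(a)] For $K\leq k\leq2K$, the Hamiltonians $H$ and $\hat H$ have the same $k$-periodic orbits with action in $W$, and they agree near these orbits.
\item[(b)] Let $K\leq k<k'\leq2K$ with $k'-k\leq K/2$, and let $\eps=E(k'-k)$. If $I\pm\eps\subset W$, then over any field the natural map
\[
\HF_*^{I-\eps}(\hat H^{(k')})\to\HF_*^{I+\eps}(\hat H^{(k')})
\]
factors through $\HF^I_*(\hat H^{(k)})$.
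\end{enumerate}
\end{lemma}

\begin{proof}
Let $M=T^*B$. Integrating (H1) and (H2) along rays in the fibers, we find $b\geq h_0$ and $b'\geq0$ such that
\begin{equation}
\label{eq:twosided}
H\geq\tfrac12h_0|\xi|^2-b'\ \text{ everywhere},\qquad H\leq b|\xi|^2\ \text{ for }|\xi|\geq1.
\end{equation}
Let $R$ be large and write $r=|\xi|$. Choose a convex function $h(r)$ which equals $br^2$ for $r\leq2R$ and is linear for large $r$. We choose its slope so that no integer multiple of it is the length of a closed geodesic. Let $\chi(r)$ be non-decreasing, equal to $0$ for $r\leq R$ and to $1$ for $r\geq3R/2$. Put
\[
\hat H=(1-\chi)H+\chi h,\qquad D=\{r\leq2R\}.
\]

The set $D$ is invariant under the flow of $\hat H$. On $D$, the function $\hat H$ satisfies (H1), (H3) and \eqref{eq:twosided} with the same constants as $H$. For (H1) this holds because the additional term $r\chi'\cdot(br^2-H)$ is non-negative. A $k$-periodic orbit of $\hat H$ outside $D$ has action $k(rh'-h)\geq4bR^2k$, which lies above $W$ when $k\geq K$.

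Now let $x$ be a $k$-periodic orbit of $G=H$ or $G=\hat H$ with action in $W$, where $K\leq k\leq2K$. In what follows, $C$ denotes constants independent of $K$ and $R$. By \eqref{eq:twosided}, the function $g(t)=G_t(x(t))+b'+1$ is comparable to $(1+|\xi(t)|)^2$. So \eqref{eq:L2} gives $\int_0^kg\,dt\leq Ck$ and $\min g\leq C$. Since $\dot g=\partial_tG$, condition (H3) gives
\[
\Big|\frac{d}{dt}\,g^{2-\sigma/2}\Big|\leq Cg .
\]
Integrating, we obtain $\max g\leq CK^{2/(4-\sigma)}=CK^{1-2\alpha}$. If $H$ is autonomous outside a compact set, then $\dot g=0$ wherever $g$ exceeds a fixed constant. In that case $\max g\leq C$, which is the same bound with $\alpha=1/2$. We now take $R^2$ to be a large constant multiple of $K^{1-2\alpha}$. Then all these orbits lie in $\{r<R\}$, which proves (a).

For (b), extend $h|_{[0,2R]}$ to a smooth non-decreasing function $v\leq5bR^2$ that is constant for large $r$. Let $V=\hat H$ on $D$ and $V=v(r)$ outside $D$. Put $E=1+\max|V|$, so that $E\leq C_0K^{1-2\alpha}$. Reparametrize time so that $\hat H$ and $V$ vanish near integer times. Define $k'$-periodic Hamiltonians $F$ and $F'$ by
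\[
F=F'=\hat H\ \text{ for }t\in[0,k],\qquad F=0,\ \ F'=V\ \text{ for }t\in[k,k'].
\]

The Hamiltonian $F$ is a reparametrization of $\hat H^{(k)}$. The Hamiltonian $F'$ equals $\hat H^{(k')}$ on $D$, and its orbits outside $D$ have action
\[
k(rh'-h)+(k'-k)(rv'-v)\geq4bR^2K-\tfrac52bR^2K>3\delta K.
\]
By the maximum principle, $F'$ and $\hat H^{(k')}$ have the same filtered Floer complex in $W$. Since $\int\max|F_t-F'_t|\,dt\leq\eps$, statement (b) follows from \eqref{eq:cont}.

For closed $M$, take $\hat H=V=H$ and define $E$, $F$ and $F'$ in the same way.
\end{proof}

\subsection{Smith theory in a range of degrees}

\begin{prop}
\label{prop:Smith}
Let $K$ be large and let $p\in[K,2K]$ be a prime with $N(1)+N(p)\leq\nu$. For every interval $I\subset W$ containing $0$ there is an integer $e$ such that
\[
|e-p\Delta(y)|\leq(2n+4)\nu\quad\text{and}\quad\HF^I_e(\hat H^{(p)};\F_p)\neq0.
\]
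\end{prop}

\begin{proof}
By Lemma~\ref{lem:hat}(a), the orbits of $\hat H^{(p)}$ with action in $I$ have at most $\nu$ distinct mean indices. At most $2n+3$ integers lie within distance $n+1$ of each of them. Hence there are integers $e_-<p\Delta(y)<e_+$, both within $(2n+4)\nu$ of $p\Delta(y)$, whose distance from all these mean indices exceeds $n+1$.

Every non-simple orbit with action in $I$ is the iterate $x^p$ of a one-periodic orbit $x$ of action zero. Let $Y$ be the set of those $x$ for which $e_-<p\Delta(x)<e_+$. Then $y\in Y$.

We first move $Y$ to an action level of its own. Let $f\colon S^1\times M\to\R$ be equal to $1$ near the graphs of the orbits in $Y$ and be supported in a small neighborhood of them. For small $s>0$, the Hamiltonian $F_0=\hat H-sf$ has the same $p$-periodic orbits as $\hat H$. The orbits $x^p$ with $x\in Y$ now have action $ps$, and all other actions are unchanged. Choose $s$ and a small interval $J\ni s$ such that $pJ\subset I$ and no other orbit has action in the closure of $pJ$. Since $y$ is rotating,
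\begin{equation}
\label{eq:J}
\HF_*^J(F_0;\F_p)=\bigoplus_{x\in Y}\HF_*(H,x;\F_p)\neq0.
\end{equation}

Let $F$ be a $C^2$-small one-periodic perturbation of $F_0$ such that $F^{(p)}$ is non-degenerate. Then $F$ also satisfies $\HF^J_*(F;\F_p)\neq0$, and its complex $C^*_I$ computes the dual of $\HF^I_*(\hat H^{(p)};\F_p)$. Each generator of $C^*_I$ is close to an orbit of $F_0^{(p)}$, and its degree is within $n+1$ of the mean index of that orbit. It follows that:
\begin{enumerate}
\item $C_I^{e_-}=C_I^{e_+}=0$;
\item every generator with action in $pJ$ has degree in $(e_-,e_+)$;
\item every generator with degree in $(e_-,e_+)$ and action outside $pJ$ is close to a simple orbit. By \eqref{eq:free}, these generators are permuted freely.
\end{enumerate}

By (T1), $\hat d$ raises the degree in $C^*_I$ by at most one. So (1) implies that $C_I^{<e_-}\otimes\mathcal R\subset C_I^{<e_+}\otimes\mathcal R$ are subcomplexes of $\hat C_I$. Their quotient is
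\[
Q=C'\otimes\mathcal R,\qquad\text{where}\quad C'=\bigoplus_{e_-<e<e_+}C_I^e .
\]

Filter $Q$ by action. The parts above and below $pJ$ are acyclic by (3) and (T2). By (2), the part in $pJ$ is the whole complex $\hat C_{pJ}$, which is not acyclic by (T3) and \eqref{eq:J}. Hence $H^*(Q)\neq0$.

Now filter $Q$ by the degree in $\mathcal R$ instead. This filtration is finite in each total degree, and by (T1) its first page is $H^*(C',d)\otimes\mathcal R$. Thus $H^e(C',d)\neq0$ for some $e\in(e_-,e_+)$. By (1), this group equals $H^e(C_I^*,d)$.
\end{proof}

\begin{rmk}
\label{rmk:nonres}
Let $M$ be closed, and suppose that every one-periodic orbit with mean index $\Delta(y)$ has the same action as $y$. If $\nu\leq cp$ with $c$ small, then no other one-periodic orbit has $p\Delta(x)\in(e_-,e_+)$. The proof then works for $I=\R$ and gives $\HF_e(H^{(p)};\F_p)\neq0$ with $|e|>n$, which is impossible. So in this case $N(1)+N(p)>cp$ for all large primes, and $P(K)$ grows at least like $K^2/\log K$.
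\end{rmk}

\subsection{Comparison of different primes}

Divide $[K,2K]$ into $\lceil4E/\delta\rceil$ intervals of length at most $\delta K/(4E)$. Fix one of them, and let $p_1<\dots<p_l$ be the primes in it with $N(1)+N(p_i)\leq\nu$. Put $\eps_j=E(p_j-p_{j-1})$ for $j\geq2$, so that $\sum\eps_j\leq\delta K/4$.

Given $a\in(\delta K,2\delta K)$, call a $p_j$-periodic orbit \emph{marked} if $j=1$, or if $j\geq2$ and its action is within $\eps_j$ of $a$ or of $-a$. As always, orbits are counted up to time shifts. Averaged over $a$, the number of marked orbits with $j\geq2$ is at most
\[
\sum_{j\geq2}\nu\,\frac{2\eps_j}{\delta K}\leq\frac\nu2 .
\]
So for a set of $a$ of positive measure there are at most $2\nu$ marked orbits in total. Choose such an $a$ for which none of the numbers $\pm a$ and $\pm a\pm\eps_j$ is the action of a $p_i$-periodic orbit. Let $I=(-a,a)$.

Fix $i$, and let $e$ be the degree given by Proposition~\ref{prop:Smith} for $p_i$ and $I$. We claim that some marked orbit has mean index within $n+1$ of $e$. Suppose not. We show by downward induction on $j\leq i$ that
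\begin{equation}
\label{eq:induction}
\HF^I_e(\hat H^{(p_j)};\F_{p_i})\neq0 .
\end{equation}
The coefficient field is $\F_{p_i}$ throughout the induction, and the case $j=i$ holds by the choice of $e$.

Assume \eqref{eq:induction} for some $j\geq2$. By \eqref{eq:support}, the $p_j$-periodic orbits with action within $\eps_j$ of $\pm a$ have no local homology in the degrees $e-1$, $e$ and $e+1$. The long exact sequences of action intervals then show that the natural maps
\[
\HF_e^{I-\eps_j}(\hat H^{(p_j)})\to\HF_e^{I}(\hat H^{(p_j)})\to\HF_e^{I+\eps_j}(\hat H^{(p_j)})
\]
are isomorphisms. Their composition is therefore non-zero. By Lemma~\ref{lem:hat}(b) it factors through $\HF^I_e(\hat H^{(p_{j-1})})$, which proves \eqref{eq:induction} for $j-1$.

For $j=1$, \eqref{eq:induction} and \eqref{eq:support} give a $p_1$-periodic orbit with mean index within $n$ of $e$. This orbit is marked, a contradiction. The claim is proved.

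It follows that each $p_i\Delta(y)$ lies within $(3n+5)\nu$ of the mean index of a marked orbit. Since $\Delta(y)\neq0$, the primes $p_i$ are covered by at most $2\nu$ intervals of length $(6n+10)\nu/|\Delta(y)|$. Summing over the $\lceil4E/\delta\rceil$ pieces of $[K,2K]$ and using $E\leq C_0K^{1-2\alpha}$ proves Theorem~\ref{thm:cover}.\qed

\section{Proof of Theorem \ref{thm:main}(i)}
\label{sec:linear}

We may assume that $N(k)<\infty$ for every $k$. In this section the coefficient field is $\F_2$.

\subsection{Spectral invariants}

Consider Hamiltonians $F$ that differ from some $H^{(k)}$ by a compactly supported function vanishing near integer times. Let $\rho(F)$ be the infimum of those $a$ for which $[B]$ lies in the image of $\HF_n^{(-\infty,a)}(F)$. We use three standard properties.
\begin{enumerate}
\item[\textbf{(S1)}] If only finitely many orbits have action near $\rho(F)$, then there is an orbit $x$ with $\A(x)=\rho(F)$ and $\HF_n(F,x)\neq0$. We call it a \emph{carrier}.
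\item[\textbf{(S2)}] $|\rho(F)-\rho(F')|\leq\int\max|F_t-F'_t|\,dt$ if $F$ and $F'$ have the same period.
\item[\textbf{(S3)}] The concatenation of $F$ and $F'$ has spectral invariant at most $\rho(F)+\rho(F')$.
\end{enumerate}
The last property holds because the pair-of-pants product respects the action filtration and corresponds to the loop product, whose unit is $[B]$; see \cite{AS2}.

Put $\rho_k=\rho(H^{(k)})$ and $a_k=\rho_k/k$. By (S3) and \eqref{eq:L2}, the sequence $a_k$ converges to $\bar a=\inf a_k\geq-h_1$. The next lemma is a variant of the Lusternik--Schnirelmann inequality for the product due to Ginzburg and G\"urel \cite{GG4}.

\begin{lemma}
\label{lem:equality}
If $\rho_{k+l}=\rho_k+\rho_l$, then $H^{(k+l)}$ has a carrier which, as a curve $\R\to M$, is also a $k$-periodic orbit.
\end{lemma}

\begin{proof}
Choose $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$. Choose $f\in C_c^\infty((0,1)\times M)$ which equals $\beta(t)$ near the graphs of all $k$-periodic orbits and vanishes near the graphs of all other $(k+l)$-periodic orbits. Let $F_s$ and $F'_s$ be obtained from $H^{(k)}$ and $H^{(k+l)}$ by adding $sf$ during the first unit of time.

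By compactness, for small $s>0$ no new orbits appear below any fixed action level. The actions of the $k$-periodic orbits drop by $s$. The other actions, and all local Floer homology groups, stay the same. The action spectra are finite, so (S1) and (S2) give $\rho(F_s)=\rho_k-s$. By (S3), $\rho(F'_s)\leq\rho_{k+l}-s$.

By (S2), for small $s$ a carrier $x$ of $F_s'$ has unperturbed action $\rho_{k+l}$. So $x$ is a carrier of $H^{(k+l)}$. Its action has dropped, and hence it is a $k$-periodic orbit.
\end{proof}

\subsection{Counting the carriers}

Define the \emph{weight} of a set $Z$ of simple orbits to be the sum of the reciprocals of their periods. Suppose that every element of a set of integers $U\subset[1,X]$ is a multiple of the period of some orbit in $Z$. Then $Z$ has weight at least $|U|/X$.

It suffices to find an integer $D\geq 2$ and pairwise disjoint sets $Z_K$, for all large $K=D^i$, which have periods $O(K)$ and weights bounded away from zero.

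\emph{Case 1: some $H^{(m)}$ has a symplectically degenerate minimum.} By Theorem~\ref{thm:SDM} and \eqref{eq:support}, for each large $k$ there is a $km$-periodic orbit $x_k$ with $1\leq\Delta(x_k)\leq2n+1$. Let $Z_K$ consist of the simple orbits underlying the $x_k$ with $K<k\leq2K$. Its weight is at least $1/(2m)$. The mean index per unit time of each of its elements lies in $[\frac1{2Km},\frac{2n+1}{Km})$. So we can take $D=4n+2$.

\emph{Case 2: no iterate of $H$ has a symplectically degenerate minimum.} We first show that $a_m>\bar a$ for all $m$. If $a_m=\bar a$, then $\rho_{km}=k\rho_m$ for all $k$. By Lemma~\ref{lem:equality}, each $H^{(km)}$ then has a carrier of the form $x^k$ with $x$ an $m$-periodic orbit, and $0\leq k\Delta(x)\leq2n$. There are only finitely many such $x$, so $\Delta(x)=0$ when $k$ is large. Then $x^k$ is a symplectically degenerate minimum, contrary to our assumption.

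Let $t_K$ be the $K$th largest of the numbers $a_k$ with $K<k\leq8K$, counted with multiplicity. Then $t_K>\bar a$ and $t_K\to\bar a$. Hence, for large $K$, the number $t_K$ is not the action of a one-periodic orbit. We claim that for such $K$
\begin{equation}
\label{eq:strict}
a_j<t_K\quad\text{for all }j>16K.
\end{equation}

By (S3), the set $S=\{k:a_k\leq t_K\}$ is closed under addition. It omits at most $2K-1$ integers in $[1,8K]$. For $4K<j\leq12K$ there are at least $4K$ integers $i$ such that $i$ and $j-i$ both lie in $[1,8K]$. For at most $4K-2$ of them, one of these two numbers is not in $S$. Thus $j\in S$, and consequently $S$ contains every integer greater than $4K$.

Suppose that $a_j=t_K$ for some $j>16K$. For $4K<k<j-4K$ we have
\[
jt_K=\rho_j\leq\rho_k+\rho_{j-k}\leq jt_K,
\]
which forces $a_k=t_K$. In particular, $\rho_{2k+1}=\rho_k+\rho_{k+1}$ for $k=4K+1$. Lemma~\ref{lem:equality} now gives a carrier of $H^{(2k+1)}$ whose lift to the universal cover has the coprime periods $k$ and $2k+1$. This carrier is therefore an iterate of a one-periodic orbit of action $t_K$. This contradiction proves \eqref{eq:strict}.

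For each $k\in(K,8K]$ with $a_k\geq t_K$, choose a carrier of $H^{(k)}$. Let $Z_K$ be the set of the underlying simple orbits. There are at least $K$ such $k$, so $Z_K$ has weight at least $1/8$. Its elements have action per unit time at least $t_K$. By \eqref{eq:strict}, we can take $D=16$.

This proves that $\sum_{k\leq K}N(k)/k\geq c\log K$. If $P(K)=o(K)$, summation by parts would make this sum $o(\log K)$. Hence $\limsup P(K)/K>0$.\qed

\section{Proof of Theorem \ref{thm:Tonelli}}
\label{sec:Tonelli}

We construct a $\Z_p$-equivariant sphere of loops whose dimension and maximal action are both proportional to $p$, and then apply a Borsuk--Ulam argument. The sphere combines two known devices: Bangert's way of deforming an iterated loop a few periods at a time \cite{Ba}, and the sweepouts by zero sets of polynomials used by Gromov and Guth \cite{Gut}. For an earlier use of $\Z_p$-index theory for subharmonic solutions, see \cite{Ta}.

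\subsection{The action functional}

Let $L$ be the Lagrangian dual to $H$. By \cite{AF}, $N(1)\geq1$, and $N(1)=\infty$ if $B$ is simply connected. So the universal cover $\tilde B\to B$ is non-trivial.

Let $z$ be a one-periodic orbit of least action, viewed as a loop in $B$. Adding a constant to $L$, we assume that its action is zero. Fix $\delta\in(0,1]$ such that every one-periodic orbit with action at most $\delta$ has action zero.

Take two distinct lifts $z_\pm$ of $z$ to $\tilde B$. Choose a smooth map $w\colon[0,1]\times S^1\to\tilde B$ with $w(0,\cdot)=z_-$ and $w(1,\cdot)=z_+$. Let $R_0$ bound the speed of all curves $t\mapsto w(u(t),t)$ with $|\dot u|\leq1$. Let $C_1\geq1$ bound $L$ on vectors of length at most $R_0$.

Fix a large prime $p$. By the convex quadratic modification of \cite{AF}, see also \cite{Ma}, there are $R>R_0$ and a one-periodic Lagrangian $L_0$ with the following properties:
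\begin{itemize}
\item $L_0=L$ on vectors of length at most $R$.
\item Let $\Lambda$ be the Hilbert manifold of contractible $W^{1,2}$-loops $\R/p\Z\to B$. The action functional $\mathcal S$ of $L_0$ on $\Lambda$ is $C^1$, is bounded below, and satisfies the Palais--Smale condition.
\item The critical points with $\mathcal S\leq\delta p$ have speed less than $R$. So they are orbits of $L$ with the same action.
\end{itemize}
The space $\tilde\Lambda$ of $p$-periodic $W^{1,2}$-loops in $\tilde B$ is a covering of $\Lambda$. The group $\Z_p$ acts on both spaces by time shifts and preserves $\mathcal S$.

\subsection{An equivariant sphere of loops}

Let $j=\lfloor\delta p/(6C_1)\rfloor$, so that $j<p$. The real $p$-periodic trigonometric polynomials of degree at most $j$ form the representation
\[
\mathcal V=\R\oplus\C_1\oplus\dots\oplus\C_j
\]
of $\Z_p$, where every character $\C_i$ is non-trivial. For $f$ in the unit sphere $S(\mathcal V)$, set
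\[
u_f(t)=\int_{t-1}^t\mathbf 1_{\{f>0\}}(s)\,ds,\qquad\Gamma(f)(t)=w(u_f(t),t).
\]
A non-zero $f$ has at most $2j$ zeros in $\R/p\Z$. Hence $\mathbf 1_{\{f>0\}}\in L^2$ depends continuously on $f$, and $\Gamma\colon S(\mathcal V)\to\tilde\Lambda$ is continuous. The map $\Gamma$ is equivariant and sends the two constant functions to $z_\pm$.

If $f$ has no zero in $[i-1,i+1]$, then $\Gamma(f)$ follows $z_+$ or $z_-$ on $[i,i+1]$, and this interval contributes zero to the action. At most $6j$ unit intervals remain. Since $|\dot u_f|\leq1$, each of them contributes at most $C_1$. Thus
\begin{equation}
\label{eq:sweep}
\mathcal S\circ\Gamma\leq6C_1j\leq\delta p .
\end{equation}

\subsection{The Borsuk--Ulam argument}

We show that $\mathcal S$ has at least $j/(2n+1)$ critical values in $(-\infty,\delta p]$. All of them except zero are actions of simple orbits, so this proves Theorem~\ref{thm:Tonelli}.

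Suppose instead that these critical values are $a_1,\dots,a_s$ with $(2n+1)s<j$. Choose pairwise orthogonal subspaces $\mathcal V_1,\dots,\mathcal V_s$ of $\mathcal V$, each a sum of $2n+1$ of the summands $\C_i$.

Let $U_0\subset\Lambda$ be a union of disjoint, evenly covered, invariant balls around the finitely many non-simple orbits of action zero. Choose a continuous invariant function $g_0\colon\tilde\Lambda\to\R$ which is positive on the component of the preimage of $U_0$ containing $z_+$, and negative on all other components. In particular, $g_0(z_-)<0$.

Let $Z_i$ be the set of critical points at level $a_i$ that lie outside $U_0$. It is compact, and $\Z_p$ acts freely on it by \eqref{eq:free}. Initial conditions embed $Z_i$ in $TB$, so $Z_i/\Z_p$ has covering dimension at most $2n$. Hence $Z_i/\Z_p$ is covered by $2n+1$ open sets over each of which $Z_i\to Z_i/\Z_p$ is trivial. Over the $l$th set there is an equivariant map to the unit circle of the $l$th summand of $\mathcal V_i$. A partition of unity combines these maps into an equivariant map $Z_i\to\mathcal V_i\setminus\{0\}$. By Tietze's theorem and averaging, it extends to a continuous equivariant map $g_i\colon\Lambda\to\mathcal V_i$.

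Let $U_i=\{g_i\neq0\}$ if $a_i\neq0$, and $U_i=\{g_i\neq0\}\cup U_0$ if $a_i=0$. Then $U_i$ is an invariant neighborhood of the critical set at level $a_i$. For some $\eps>0$, the equivariant deformation lemma pushes $\{\mathcal S\leq a_i+\eps\}\setminus U_i$ into $\{\mathcal S\leq a_i-\eps\}$, keeping all critical points fixed. We apply it successively, from the level $\delta p$ down to the minimum of $\mathcal S$. This gives maps $\psi_i\colon\Lambda\to\Lambda$, equivariantly homotopic to the identity relative to the critical points, such that every $\gamma$ with $\mathcal S(\gamma)\leq\delta p$ satisfies $\psi_i(\gamma)\in U_i$ for some $i$.

Let $\tilde\psi\colon\tilde\Lambda\to\tilde\Lambda$ be obtained by lifting the homotopy of the map $\psi_i$ with $a_i=0$. It is equivariant and fixes $z_\pm$. For $\tilde\gamma\in\tilde\Lambda$ lying over $\gamma$, put
\[
\Phi(\tilde\gamma)=\big(g_0(\tilde\psi\tilde\gamma),\,g_1(\psi_1\gamma),\dots,g_s(\psi_s\gamma)\big)\in\R\oplus\mathcal V_1\oplus\dots\oplus\mathcal V_s\subsetneq\mathcal V .
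\]
The map $\Phi$ is equivariant and has no zero in $\{\mathcal S\leq\delta p\}$.

By \eqref{eq:sweep}, normalizing $\Phi\circ\Gamma$ gives an equivariant self-map of $S(\mathcal V)$. It is not surjective, so its degree is zero. On the other hand, it is the identity on the fixed point set, which consists of the two constant functions. The degree of a $\Z_p$-equivariant self-map of a representation sphere is congruent modulo $p$ to its degree on the fixed point set; see \cite{tD}. So the degree is congruent to $1$ modulo $p$. This contradiction proves Theorem~\ref{thm:Tonelli}.\qed

\end{document}
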